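\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{notation}{Notation}

\newcommand{\M}{{\mathcal M}}
\newcommand{\Mbar}{{\overline{\mathcal M}}}
\newcommand{\Sbar}{{\overline{\mathcal S}}}
\newcommand{\Ann}{\operatorname{Ann}}

\begin{document}
\title[Lefschetz theorems and super Weil-Petersson volumes]
{Lefschetz theorems for nef vector bundles\\
and the super Weil-Petersson volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomology of a projective manifold modulo the annihilator of the
top Chern class of an arbitrary nef vector bundle is shown to satisfy
the hard Lefschetz theorem and the Hodge-Riemann relations. A weak
Lefschetz theorem is also obtained. As a consequence, each component of
the moduli space of super Riemann surfaces of genus $g$ behaves
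cohomologically like a projective manifold of dimension $g-1$ polarized
by the Weil-Petersson class.
\end{abstract}

\maketitle

In this note we establish the Lefschetz theorems and the Hodge-Riemann
relations for the intersection theory of two dimensional supergravity.
The Weil-Petersson volumes, whose genus expansion was found by
P.~Zograf \cite{Z}, are the top self-intersections of the ample class
$\kappa_1$ on $\Mbar_{g,n}$, so they belong to classical Hodge theory.
Their supersymmetric analogues, studied by D.~Stanford and E.~Witten
\cite{SW} and by P.~Norbury \cite{N1,N2}, are integrals of powers of
$\kappa_1$ against the top Chern class of a vector bundle on the moduli
space of spin curves. Similar classes exist for $r$-spin curves
\cite{CGG}. C.~Faber conjectured \cite{F} that the tautological ring of
$\M_g$ behaves like the algebraic cohomology of a projective manifold
of dimension $g-2$. We prove a statement of this kind for the super
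volumes, in every genus and for all cohomology classes (Theorem 3
below). It is deduced from two results valid for all nef vector bundles
(Theorems 1 and 2).

We first fix the terminology. Let $X$ be a connected complex projective
manifold of dimension $d$. Cohomology is taken with complex
coefficients. For a vector bundle $E$ on $X$, let $\mathbb P(E)$ be the
bundle of its one dimensional quotients. The bundle $E$ is nef if
$\mathcal O_{\mathbb P(E)}(1)$ is nef. Put
$$\epsilon_{p,q}=i^{p-q}(-1)^{(p+q)(p+q-1)/2},\qquad\text{so that}\quad
\epsilon_{p+1,q+1}=-\epsilon_{p,q}.$$

\begin{notation}
For a real class $c\in H^{e,e}(X)$ put $m=d-e$ and
$$A(c)=H^*(X)/\Ann(c).$$
This bigraded algebra has a perfect pairing
$(\alpha,\beta)\mapsto\int_Xc\,\alpha\beta$ between $A^k(c)$ and
$A^{2m-k}(c)$. We call $c$ a {\em Lefschetz class} if the following
holds for every ample real class $h$ and every $k\le m$.
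\begin{itemize}
\item[(HL)] The map $h^{m-k}:A^k(c)\to A^{2m-k}(c)$ is bijective.
\item[(HR)] If $\alpha\in A^{p,q}(c)$, $p+q=k$, is nonzero and
primitive (i.e., $h^{m-k+1}\alpha=0$ in $A(c)$), then
$\epsilon_{p,q}\int_Xc\,h^{m-k}\alpha\bar\alpha>0$.
\end{itemize}
\end{notation}

The descent lemma of E.~Cattani, A.~Kaplan and W.~Schmid \cite{CKS}
(see also \cite{KK}, and \cite{Ca} for the form used here) states that
\begin{equation}\label{descent}
\text{\em every product of nef divisor classes is a Lefschetz class.}
\end{equation}
Our first result extends it to bundles of any rank.

\begin{thm}
The top Chern class of a nef vector bundle on $X$ is a Lefschetz class.
\end{thm}

The second result locates the annihilator up to the middle degree.

\begin{thm}
Let $E$ be a nef bundle of rank $e$ on $X$, let $h$ be an ample class,
and let $D\subset X$ be Zariski closed. Suppose that there is
$\delta>0$ with the following property: for every map $\varphi:B\to X$
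from a smooth projective curve with $\varphi(B)\not\subset D$, all
quotient line bundles of $\varphi^*E$ have degree at least
$\delta\deg\varphi^*h$. Then every $\alpha\in H^k(X)$ with $k\le d-e$
and $c_e(E)\,\alpha=0$ restricts to zero on $X\setminus D$.
\end{thm}

Now let $2g-2+n>0$ and $r\ge2$. Denote by $\Sbar$ any connected
component of the moduli stack of twisted stable $n$-pointed curves of
genus $g$ endowed with a line bundle $L$ and an isomorphism
$L^{r}\cong\omega_{\log}$ (see \cite{Ch,N1,CGG}). It is a smooth proper
Deligne-Mumford stack whose coarse space is finite over that of
$\Mbar_{g,n}$. In particular, the Weil-Petersson class $\kappa_1$ is
ample on it \cite{Co}. Let $\mathcal S\subset\Sbar$ be the locus of
smooth curves and $\pi$ the projection from the universal curve. Since
$L$ has positive degree on every component of every fibre,
$$\mathcal E=\pi_*(\omega_\pi\otimes L)=(R^1\pi_*L^{-1})^\vee$$
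is a vector bundle whose formation commutes with base change.
Notation 1 applies to $\Sbar$ without change.

\begin{thm}
Put $c=c_{\rm top}(\mathcal E)$ and
$m=3g-3+n-\operatorname{rk}\mathcal E$.

{\rm (a)} The class $c$ is a Lefschetz class on $\Sbar$. In particular,
{\rm (HL)} and {\rm (HR)} hold in $A(c)$ for the Weil-Petersson class.

{\rm (b)} For $k\le m$ the restriction $H^k(\Sbar)\to H^k(\mathcal S)$
factors through $A^k(c)$. Thus the pure cohomology
$W_kH^k(\mathcal S)$, which contains $W_kH^k(\M_{g,n})$, is a quotient
of $A^k(c)$.
\end{thm}

\begin{rem}
Let $r=2$, and let all markings be of Neveu-Schwarz type. Then
$\operatorname{rk}\mathcal E=2g-2+n$ is the number of odd moduli of a
super Riemann surface, and $m=g-1$. Up to normalization, the sum of the
pushforwards of $c$ from all components is Norbury's class
$\Theta_{g,n}$, and the sum of the integrals
$$\int_{\Sbar}c\,\exp\Bigl(2\pi^2\kappa_1+
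\frac12\sum_{i=1}^nb_i^2\psi_i\Bigr)$$
is the super Weil-Petersson volume with boundary lengths $b_i$
\cite{N2,SW}. At the other extreme, for $n=0$ and $r=2g-2$ we have
$\operatorname{rk}\mathcal E=g$ and $m=2g-3$.
\end{rem}

\begin{rem}
For ample $E$, S.~Bloch and D.~Gieseker \cite{BG} proved that
$c_e(E)h^{m-k}$ is bijective on $H^k(X)$. In that case (HR) follows by
deforming $E$ to its twists by large multiples of $h$, an argument used
by J.~Ross and M.~Toma \cite{RT}. For globally generated $E$ one can
use the smooth zero locus of a general section. Neither argument covers
nef bundles: they need not have sections, and the annihilator jumps in
the limit of ample twists. Like Bloch and Gieseker, we work on
$\mathbb P(E)$.
\end{rem}

The proof of Theorem 1 rests on the following lemma. Part (i) is a case
of the purity theorem of \cite{CKS,KK}. We include a direct proof,
since part (ii) comes from the same computation.

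\begin{lemma}
Let $\zeta$ be a product of $j$ nef classes on a projective manifold
$P$. Put $V=A(\zeta)$, $N=\dim P-j$, and write $\int x$ for
$\int_P\zeta x$. Let $t,h$ be nef classes such that $\ell=t+h$ is
ample. Suppose that $u\in V^{p,q}$ satisfies $thu=0$, and put $k=p+q$.

{\rm (i)} If $k\le N-2$, there is $v\in V^{p,q}$ with $hv=0$ and
$t(u-v)=0$.

{\rm (ii)} If $k=N-1$, and $v\in V^{p,q}$ satisfies $\ell v=tu$, then
$$\epsilon_{p,q}\int tu\bar u\;\ge\;\epsilon_{p,q}\int\ell v\bar v.$$
\end{lemma}

{\em Proof of Lemma 1.} By (\ref{descent}), the classes $\zeta$,
$\zeta t$ and $\zeta h$ are Lefschetz classes. Primitivity will always
refer to $\ell$.

(i) Put $a=N-k-2\ge0$. The Lefschetz decomposition of $V^{p+1,q+1}$
gives
$$tu=\ell v+z,\qquad \ell^{a+1}z=0.$$
With $v'=u-v$ we have $hu=\ell v'-z$. Multiplying these two expressions
by $h$ and by $t$, respectively, we get
\begin{equation}\label{z}
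hz=-\ell hv,\qquad tz=\ell tv'.
\end{equation}
Hence $\ell^{a+2}hv=\ell^{a+2}tv'=0$. In other words, $v$ is primitive
in $A(\zeta h)$ and $v'$ is primitive in $A(\zeta t)$. It also follows
from (\ref{z}) that $\ell^{a+1}(tv'-hv)=\ell^{a+1}z=0$. Therefore
\begin{align*}
\int\ell^az\bar z&=\int\ell^au\,t\bar z
=\int\ell^{a+1}(v+v')\,t\bar v'\\
&=\int\ell^{a+1}h\,v\bar v+\int\ell^{a+1}t\,v'\bar v'.
\end{align*}
Multiply this identity by $\epsilon_{p,q}$. The left hand side becomes
nonpositive, because $z$ is primitive of type $(p+1,q+1)$. Both terms
on the right become nonnegative. So they vanish, and (HR) gives
$hv=tv'=0$ in $V$.

(ii) Again put $v'=u-v$. Then $tv'=hv$ and $\ell hv=htu=0$. Thus $v$
and $v'$ are primitive classes of middle degree in $A(\zeta h)$ and
$A(\zeta t)$, respectively. We have
\begin{align*}
\int tu\bar u&=\int\ell v\bar v+\int v\,t\bar v'+\int hv\,\bar v'\\
&=\int\ell v\bar v+\int h\,v\bar v+\int t\,v'\bar v',
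\end{align*}
and the last two terms become nonnegative after multiplication by
$\epsilon_{p,q}$. This proves the lemma.

\medskip
{\em Proof of Theorem 1.} Let $E$ be nef of rank $e$. We may assume
that $1\le e\le d$. Put $c=c_e(E)$, $P=\mathbb P(E)$ and
$t=c_1(\mathcal O_P(1))$, and let $\rho:P\to X$ be the projection.
Classes on $X$ are identified with their pullbacks. The
$H^*(X)$-module $H^*(P)$ is free on $1,t,\dots,t^{e-1}$, and
$$f(t)=0,\qquad\text{where}\quad
f(T)=\sum_{i=0}^e(-1)^ic_i(E)\,T^{e-i}.$$
Fix an ample class $h$ on $X$. The class $t+sh$ is ample on $P$ for
large $s$, and hence for all $s>0$, since $t$ is nef. For $s\ge0$ put
$$\gamma_s=\sum_{i=0}^ec_i(E)\,(sh)^{e-i},\qquad
w_s=\left.\frac{f(T)-f(-sh)}{T+sh}\right|_{T=t}.$$
Then $\gamma_0=c$, the class $w_s$ is a monic polynomial of degree
$e-1$ in $t$, and
\begin{equation}\label{w}
(t+sh)\,w_s=(-1)^{e-1}\gamma_s,\qquad \rho_*w_s=1.
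\end{equation}
For $0\le j\le m$ consider
$$M_j=H^*(X)/\Ann(h^j),\qquad
V_j=H^*(P)/\Ann(h^j)=\bigoplus_{i=0}^{e-1}M_j\,t^i.$$
By (\ref{descent}), $M_j$ satisfies (HL) with middle degree $d-j$.
Lemma 1 applies to $V_j$ with $N=m-j+2e-1$.

To prove (HL), we first show that for $\alpha\in H^k(X)$ and $j+k<m$
\begin{equation}\label{step}
c\,h^{j+1}\alpha=0\quad\Longrightarrow\quad c\,h^{j}\alpha=0.
\end{equation}
We may assume that $\alpha$ has pure Hodge type. The class
$u=w_0\alpha\in V_j$ has degree $k+2e-2\le N-2$, and $thu=0$ by
(\ref{w}). Take $v$ as in Lemma 1(i). The coefficient of $t^{e-1}$ in
$v$ lies in $M_j^k$ and is annihilated by $h$. It is zero, because
$k<d-j$. So the coefficient of $t^{e-1}$ in $u-v$ is $\alpha$.
Consequently, the coefficient of $t^0$ in $t(u-v)$ is
$(-1)^{e-1}c\,\alpha$. Since $t(u-v)=0$, we get $c\,\alpha=0$ in $M_j$,
which is (\ref{step}).

Applying (\ref{step}) with $j=m-k-1,\dots,0$, we see that $h^{m-k}$ is
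injective on $A^k(c)$. By duality it is bijective.

We turn to (HR). Let $\alpha\in H^{p,q}(X)$, $p+q=k\le m$, satisfy
$c\,h^{m-k+1}\alpha=0$, and take $j=m-k$. The middle degree of $M_j$ is
$k+e$, so $h^e:M_j^k\to M_j^{k+2e}$ is bijective. As $s\to\infty$ we
have $s^{-e}\gamma_s\to h^e$. Hence for large $s$ there is a unique
$\beta_s\in M_j^{p,q}$ with
$$\gamma_s\beta_s=c\,\alpha\quad\text{in }M_j,$$
and $\beta_s\to0$ as $s\to\infty$. The classes
$$u=w_0\alpha,\qquad v=w_s\beta_s$$
in $V_j$ have type $(p+e-1,q+e-1)$ and degree $N-1$. By (\ref{w}) they
satisfy $thu=0$ and $(t+sh)v=tu$. We apply Lemma 1(ii) to the nef
classes $t$ and $sh$, and integrate along the fibres of $\rho$. The
sign $(-1)^{e-1}$ in (\ref{w}) cancels the one in
$\epsilon_{p+e-1,q+e-1}=(-1)^{e-1}\epsilon_{p,q}$, and we obtain
$$\epsilon_{p,q}\int_Xc\,h^{m-k}\alpha\bar\alpha\;\ge\;
\epsilon_{p,q}\int_Xc\,h^{m-k}\alpha\bar\beta_s .$$
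Letting $s\to\infty$, we find that the Hermitian form in (HR) is
positive semidefinite on the primitive part of $A^{p,q}(c)$. By duality
and (HL), this form is nondegenerate on $A^{p,q}(c)$, which is the
orthogonal direct sum of its primitive part and $hA^{p-1,q-1}(c)$. The
form is therefore positive definite on the primitive part, and
Theorem 1 is proved.

\medskip
For Theorem 2 we need the case of a line bundle. When the bundle is
semiample, it follows from the decomposition theorem, cf.\ \cite{CM}.
In general we use an estimate of Hodge norms.

\begin{lemma}
Let $t$ be the class of a nef line bundle on a projective manifold $P$
of dimension $N$, and let $Z\subset P$ be Zariski closed. Suppose that
$\int_Yt^{\dim Y}>0$ for every subvariety $Y\not\subset Z$. If
$u\in H^k(P)$, $k<N$, and $tu=0$, then $u$ restricts to zero on
$P\setminus Z$.
\end{lemma}

{\em Proof of Lemma 2.} We may assume that $Z\ne P$. By Nakamaye's
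theorem \cite{Na}, the augmented base locus of a nef and big class is
the union of the subvarieties on which its top power has degree zero.
So there is an ample rational class $\ell$ such that the stable base
locus $Z_0$ of $t-\ell$ lies in $Z$.

For a K\"ahler class $\lambda$, let $\|u\|_\lambda$ be the $L^2$ norm
of the harmonic representative of $u$. By Weil's formula for the Hodge
star operator, it does not depend on the metric chosen in $\lambda$. We
claim that
\begin{equation}\label{norm}
\|u\|_{t+\varepsilon\ell}\to0\qquad\text{as }\varepsilon\to0.
\end{equation}
Consider the filtration $F^p=\bigoplus_{a\le N-p}H^{a,*}(P)$ of the
total cohomology. For every K\"ahler class $\lambda$, the filtration
$e^{i\lambda}F$ is a Hodge structure of weight $N$, polarized by the
intersection form with the usual signs (see \cite{Ca}). Its Hodge norm
is equivalent to $\|\cdot\|_\lambda$, with constants depending only on
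$N$. Indeed, the Lefschetz and Hodge decompositions are orthogonal for
both norms, and on each summand the norms differ by a universal factor.

Now $z\mapsto e^{zt+i\ell}F$, $\operatorname{Im}z>0$, defines a
polarized variation of Hodge structure on a punctured disc, with
monodromy $e^t$. By W.~Schmid's norm estimates \cite[Theorem 6.6]{S},
a vector invariant under the monodromy has bounded Hodge norm near the
puncture. Thus $\|u\|_{yt+\ell}$ is bounded as $y\to\infty$. Rescaling
the metric, we get
$$\|u\|^2_{t+\varepsilon\ell}=
\varepsilon^{N-k}\,\|u\|^2_{t/\varepsilon+\ell},$$
which proves (\ref{norm}).

Choose a smooth form $\theta$ in the class $t$ and a K\"ahler form
$\omega$ in the class $\ell$. The sections of a multiple of $t-\ell$
give a smooth function $\phi$ on $P\setminus Z_0$ that tends to
$-\infty$ along $Z_0$ and satisfies $\theta+dd^c\phi\ge\omega$. For
each $\varepsilon>0$ choose also a smooth function $\phi_\varepsilon$
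on $P$ such that $\theta+\varepsilon\omega+dd^c\phi_\varepsilon>0$.

Let $\eta$ be a closed form with compact support
$K\subset P\setminus Z$. Take the regularized maximum of
$\phi_\varepsilon$ and $\phi+C_\varepsilon$, where the constant
$C_\varepsilon$ is so large that the second function dominates near
$K$. The first one dominates near $Z_0$. We obtain a K\"ahler form
$\omega_\varepsilon$ on $P$ in the class $t+\varepsilon\ell$ that
equals $\theta+dd^c\phi+\varepsilon\omega$ near $K$. The $L^2$ norm of
$\eta$ with respect to $\omega_\varepsilon$ is then bounded as
$\varepsilon\to0$. By (\ref{norm}) and the Cauchy-Schwarz inequality,
$\int_Pu\wedge\eta=0$. Poincar\'e duality on $P\setminus Z$ now gives
the lemma.

\medskip
{\em Proof of Theorem 2.} We keep the notation of the proof of
Theorem 1 and put $Z=\rho^{-1}(D)$. The class $\ell=t+\delta h$ is
ample. By assumption, $2t-\ell=t-\delta h$ has nonnegative degree on
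every irreducible curve not contained in $Z$.

Let $Y\not\subset Z$ be a subvariety of dimension $b\ge1$. For
$0\le a<b$, the class $t^a\ell^{b-1-a}[Y]$ is a limit of positive
multiples of general complete intersection curves in $Y$. No component
of such a curve lies in $Z$. Hence
$$2\int_Yt^{a+1}\ell^{b-1-a}\;\ge\;\int_Yt^a\ell^{b-a},$$
and therefore $\int_Yt^b\ge2^{-b}\int_Y\ell^b>0$.

The class $u=w_0\alpha$ has degree $k+2e-2<\dim P$, and $tu=0$ by
(\ref{w}). By Lemma 2 it vanishes on $P\setminus Z$. Its coefficient of
$t^{e-1}$, which is $\alpha$, then vanishes on $X\setminus D$. This
proves Theorem 2.

\medskip
It remains to check that $\mathcal E$ has the required positivity.

\begin{lemma}
The bundle $\mathcal E$ is nef. Moreover, there is $\delta>0$ such that
for every smooth projective curve $B\to\Sbar$ meeting $\mathcal S$, all
quotient line bundles of $\mathcal E|_B$ have degree at least
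$\delta\deg_B\kappa_1$.
\end{lemma}

{\em Proof of Lemma 3.} We use two known results.

The first is the semipositivity of direct images. Let $f:Y\to B$ be a
fibration of a smooth projective surface over a curve. Let $\mathcal N$
be a line bundle numerically equivalent to an effective
$\mathbb Q$-divisor $\Delta$ whose horizontal components have
coefficients less than 1. Then
\begin{equation}\label{sp}
f_*(\omega_{Y/B}\otimes\mathcal N)\quad\text{is nef.}
\end{equation}
Indeed, the direct image twisted by the multiplier ideal of $\Delta$ is
nef \cite{PT}, \cite[Theorem 21.1]{HPS}. It is a subsheaf of full rank,
and a bundle on a curve with a nef subsheaf of full rank is nef. We may
also add a nef and big rational class to $\Delta$, since such a class
has effective representatives with arbitrarily small coefficients.

The second is a theorem of S.~Keel \cite[Theorem 0.4]{Ke}. The class
$\psi=c_1(\omega_{\log})$ on the universal curve $\Mbar_{g,n+1}$ is nef
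and big, and all subvarieties on which it is not big lie in the
boundary. By Nakamaye's theorem, in the form \cite{Bi} valid on
singular varieties, there is a rational $\delta_0>0$ such that the
stable base locus of $\psi-\delta_0\pi^*\kappa_1$ lies in the boundary.
Put
$$\chi=2g-2+n,\qquad \tau=\frac1{2\chi},\qquad
\delta=\frac{\tau\delta_0}{r}.$$

Suppose first that $B$ meets $\mathcal S$. Then the total space of the
corresponding family of twisted curves is normal. Let $f:Y\to B$ be the
minimal resolution of its coarse space, and let
$\sigma_1,\dots,\sigma_n$ be the sections. Away from the finitely many
nodes, the pushforward of $\omega_\pi\otimes L$ to the coarse space is
$\omega_{Y/B}\otimes\mathcal N$, where $\mathcal N$ is obtained by
rounding $L$ up along the sections. We extend $\mathcal N$ to $Y$,
adding enough exceptional curves to have
$$\mathcal N\equiv\frac1r\,\psi+\sum_{i=1}^na_i\sigma_i+R,\qquad
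0\le a_i\le1-\frac1r,$$
with $R$ effective and vertical. By normality, sections of
$\omega_\pi\otimes L$ extend across the nodes. Hence
$f_*(\omega_{Y/B}\otimes\mathcal N)$ is a subsheaf of full rank of
$\mathcal E|_B$.

By the choice of $\delta_0$, there is an effective $\mathbb Q$-divisor
$G\equiv\psi-\delta_0f^*\kappa_1$ on $Y$. It has degree $\chi$ on the
fibres, so its horizontal coefficients are at most $\chi$. Let $Q$ be a
line bundle on $B$ with $\deg Q<\delta\deg_B\kappa_1$. Then
$$\mathcal N-f^*Q\equiv
\Bigl(\frac{1-\tau}r\,\psi+f^*(\delta\kappa_1-Q)\Bigr)
+\Bigl(\frac\tau r\,G+\sum_{i=1}^na_i\sigma_i+R\Bigr).$$
The first summand is nef and big. The second is effective, with
horizontal coefficients at most $1-\frac1{2r}$. By (\ref{sp}), the
bundle $\mathcal E|_B\otimes Q^{-1}$ is nef. Thus every quotient line
bundle of $\mathcal E|_B$ has degree at least
$\delta\deg_B\kappa_1-1$. Applying this to finite covers of $B$ of
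unbounded degree, we get the second assertion of the lemma.

Now suppose that $B$ maps to the boundary. After a finite base change,
we normalize the family along the nodes of its generic fibre. We obtain
families of pointed twisted stable curves with smooth generic fibres,
and on each of them $L$ is an $r$-th root of $\omega_{\log}$. The
associated bundles $\mathcal E_v$ are nef by the case just treated.
Since $\omega\otimes L$ has no first cohomology on the fibres of these
families, residues give an exact sequence
$$0\to\bigoplus_v\mathcal E_v\to\mathcal E|_B\to
\bigoplus_xL|_x\to0.$$
Here $x$ runs over the generic nodes whose stabilizers act trivially on
$L$. Each $L|_x$ has degree zero, because $\omega_{\log}$ is trivial
along $x$. Hence $\mathcal E|_B$ is nef, and the lemma is proved.

\medskip
{\em Proof of Theorem 3.} A smooth proper Deligne-Mumford stack over
$\mathbb C$ with projective coarse space admits a finite flat cover by
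a projective manifold \cite{Kr,KV}. Let $\nu:X\to\Sbar$ be a connected
cover of this kind. The map $\nu^*$ is injective on $H^*(\Sbar)$ and on
$H^*(\mathcal S)$, and it takes ample classes to ample classes. In
particular, it embeds $A(c)$ into $A(\nu^*c)$.

By Lemma 3 and Theorem 1, $\nu^*c$ is a Lefschetz class. The
injectivity in (HL) and the inequalities (HR) pass to the subalgebra
$A(c)$, and duality in $A(c)$ gives the bijectivity. This proves (a).
Part (b) follows from Lemma 3 and Theorem 2, applied with
$h=\nu^*\kappa_1$ and $D=\nu^{-1}(\Sbar\setminus\mathcal S)$, since
$W_kH^k(\mathcal S)$ is the image of $H^k(\Sbar)$. The proof is
complete.

\begin{rem}
A nonzero holomorphic $p$-form $\alpha$ on $\Sbar$ has nonzero class on
$\mathcal S$. For $p\le m$ it is primitive in $A(c)$ because of its
Hodge type. Theorem 3 therefore gives
$$\epsilon_{p,0}\int_{\Sbar}c\,\kappa_1^{m-p}\alpha\bar\alpha>0
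\qquad(0\le p\le m).$$
For $p=0$ and $r=2$ this is the positivity of the super Weil-Petersson
volume for each parity of the spin structure separately.
\end{rem}

\begin{rem}
The same proof gives Theorem 3 for any projective manifold that is
finite and surjective over $\Sbar$. So part (b) also applies to the
pure cohomology of finite covers of $\mathcal S$.
\end{rem}

\begin{rem}
Our results concern the full algebra $A(c)$. The subalgebra generated by
tautological classes inherits the injectivity in (HL) and the
inequalities (HR), but we do not prove that it satisfies Poincar\'e
duality. Nor do we prove that the pushforward $\Theta_{g,n}$ is a
Lefschetz class on $\Mbar_{g,n}$ itself. No claim is made about Faber's
original conjecture.
\end{rem}

\end{document}
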